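\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\res}[1]{{\downarrow}_{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\title{A recognition theorem for permutation modules modulo $p^n$\\ and the isomorphism problem for $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
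\maketitle

\begin{abstract}
Weiss' Theorem recognizes permutation lattices for a finite $p$-group $G$ by means of a normal subgroup $N$. It requires coefficients of characteristic zero and is false modulo $p$. We prove it over rings of characteristic $p^n$, with a loss of precision equal to the exponent of $G/N$. This loss is best possible and does not depend on $N$. It follows that a $p$-group of exponent $p^e$, of any order and any nilpotency class, is determined by its group ring over $\Z/p^{e+1}\Z$ (over $\Z/2^{e+2}\Z$ if $p=2$). The same is true of infinite pro-$p$ groups of exponent $p^e$. We also give applications to Morita equivalences between blocks.

\vspace{1.5mm}
\noindent\textbf{keywords}: finite $p$-groups, permutation modules, group rings, isomorphism problem
\end{abstract}

\section{Introduction}

Fix a prime $p$. The letter $G$ always stands for a finite $p$-group, and $R$ for a complete discrete valuation ring of characteristic $0$ with prime element $\pi$ and residue field $\F$ of characteristic $p$. If $A$ is $R$ or a nonzero quotient of $R$, an $AG$-\emph{lattice} is an $AG$-module that is free of finite rank over $A$. It is a \emph{permutation module} if $G$ permutes one of its $A$-bases. The following theorem was proved by A.~Weiss for $R=\Z_p$ \cite{Weiss}, and in this generality by J.~MacQuarrie, P.~Symonds and P.~Zalesskii.

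\begin{theorem}[{\cite[Theorem 1.2]{MSZ}}]\label{weiss}
Let $N\lhd G$. If an $RG$-lattice $U$ is free as an $RN$-module and $U^N$ is an $R[G/N]$-permutation module, then $U$ is an $RG$-permutation module.
\end{theorem}

Theorem \ref{weiss} contains the theorem of Roggenkamp and Scott \cite{RS} that $\Z_pG$ determines $G$, and it is the main tool for studying Morita equivalences between blocks over $R$ (cf.\ \cite{BKL,LM,Puig}). It has two restrictive hypotheses. The first is freeness over $N$. This was removed, at the cost of further conditions, by MacQuarrie and Zalesskii \cite{MZ} when $|N|=p$ and $R=\Z_p$, and by Estanislau \cite{Est} in general.

The second hypothesis is that $R$ has characteristic zero, and it is the subject of this article. Over $\F$ the theorem fails, and so does its best known consequence: there are non-isomorphic $2$-groups with isomorphic group algebras over $\F_2$ \cite{GMR}. Margolis and Sakurai \cite{MS} showed that these particular groups are told apart by their group rings over $\Z/4\Z$. One would like to know at which point between $\F_p$ and $\Z_p$ the rigidity found by Weiss sets in. The lifting theorems of Maranda \cite{Maranda} and Higman \cite{Higman} pass from $R$ to $R/p^nR$ once $p^n$ is a suitable power of the order of the group. We show that the order plays no role, and we find the exact loss of precision.

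\begin{defn}
Let $\fb\subseteq\fa$ be proper ideals of $R$. An $(R/\fb)G$-lattice $U$ is a \emph{permutation module modulo} $\fa$ if $U/\fa U$ is an $(R/\fa)G$-permutation module. We put
$$\fq=pR\ \text{ if $p$ is odd},\qquad \fq=2\pi R\ \text{ if }p=2.$$
\end{defn}

\begin{theorem}\label{main}
Let $N\lhd G$, and suppose that the exponent of $G/N$ divides $p^e$. Let $\fa\subseteq\fq$ be an ideal of $R$, and let $U$ be an $(R/p^e\fa)G$-lattice such that:
\begin{enumerate}
\item $U\res{N}$ is free,
\item $U^N$ is a permutation module modulo $\fq$.
\end{enumerate}
Then $U$ is a permutation module modulo $\fa$.
\end{theorem}

The case $\fa=0$ contains Theorem \ref{weiss}, which our proof does not use. The case $\fa=\fq$ gives a recognition theorem in characteristic $p$. Namely, for $p$ odd, an $\F_pG$-module $M$ that is free over $N$ is a permutation module if, and only if, $M^N$ is a permutation module and $M$ lifts to $\Z/p^{e+1}\Z$. Whatever the nontrivial quotient $G/N$ may be, the modulus $p^e\fa$ cannot be replaced by a larger ideal when $p^e$ is its exponent (Example \ref{ex1}). In particular, a lift to $\Z/p^e\Z$ is not enough.

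Our main application concerns the group $V(AP)$ of units of augmentation $1$ in a group ring $AP$.

\begin{theorem}\label{units}
Let $H$ and $P$ be finite $p$-groups, with $H$ of exponent dividing $p^e$. Let $\fa\subseteq\fq$ and $A=R/p^e\fa$. For every homomorphism $\alpha:H\to V(AP)$ there are a homomorphism $\psi:H\to P$ and a unit $u$ of $(R/\fa)P$ such that
$$\alpha(h)\equiv u\,\psi(h)\,u^{-1}\pmod{\fa}\qquad\text{for all }h\in H.$$
If $AH$ and $AP$ are isomorphic $A$-algebras, then $H\simeq P$.
\end{theorem}

Since the modulus does not see the orders of $H$ and $P$, we may pass to inverse limits.

\begin{cor}\label{iso}
Put $n=e+1$ if $p$ is odd and $n=e+2$ if $p=2$. Let $H$ be a finite $p$-group, or more generally a pro-$p$ group, of exponent dividing $p^e$. If $P$ is a pro-$p$ group and the completed group rings $(\Z/p^n\Z)[[H]]$ and $(\Z/p^n\Z)[[P]]$ are isomorphic as topological rings, then $H\simeq P$.
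\end{cor}

We know of no earlier result in which one finite coefficient ring is shown to determine all $p$-groups of a given exponent $p^e$. For comparison, Tuzzolo \cite{Tuz} recently proved that $\F_pH$ determines $H$ when $p$ is odd and $H$ has exponent $p$ and class less than $p$. We do not claim that $n$ is optimal in Corollary \ref{iso}, and we do not settle the isomorphism problem over $\F_p$ for odd $p$.

Theorem \ref{main} also applies to blocks of arbitrary finite groups.

\begin{theorem}\label{blocks}
Suppose that $\F$ is algebraically closed. Let $L$ be a finite group and $B$ a block algebra of $RL$ whose defect group $D$ has exponent dividing $p^e$. Put $A=R/p^e\fq$.
\begin{enumerate}
\item If $A\otimes_RB$ is Morita equivalent over $A$ to $AP$ for a finite $p$-group $P$, then $B$ is nilpotent and $D\simeq P$.
\item Let $p$ be odd and $\pi=p$. Suppose that $D\lhd L$, and let $B'$ be a block algebra of $RL'$ with defect group $D'\lhd L'$. If $A\otimes_RB$ and $A\otimes_RB'$ are Morita equivalent over $A$, then $B$ and $B'$ are Morita equivalent over $R$ via a bimodule with trivial source. In particular, $D\simeq D'$.
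\end{enumerate}
\end{theorem}

With $R$ in place of $A$, part 1 is a theorem of Puig \cite[Theorem 8.2]{Puig}. With $\F$ in place of $A$, Zhang and Zhou \cite{ZZ} prove that $B$ is nilpotent, but $D\simeq P$ is false by \cite{GMR}. For self-equivalences over $R$, part 2 should be compared with \cite{LM}.

From \cite{Weiss} we take the reduction to a central subgroup of order $p$ and the passage to a $p$-th root of unity. Inductions that split off summands induced from proper subgroups are also familiar in this subject (cf.\ \cite{MSZ}). An induction of this kind loses precision at every step, and so by itself leads to a modulus that grows with the group. The new point is Proposition \ref{rigid}, which restores the lost precision after each step by examining only cyclic subgroups.

\section{Preliminaries}

In this section $A$ is $R$ or a nonzero quotient of $R$, and $\overline U=U/\pi U$. We write $\Tr_K^G$ for the relative trace and $U_N$ for the $N$-coinvariants of $U$. The following standard facts are used without comment.

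The ring $AG$ is local, so an element of $A[G/K]$ generates this module exactly when its augmentation is a unit. By the Krull--Schmidt Theorem, direct summands of permutation modules are permutation modules. A permutation module $U$ has trivial action if $\overline U$ does. The \emph{point stabilizers} of a permutation module are the stabilizers of the elements of a permuted basis. They are the vertices of the indecomposable summands of $\overline U$, and so do not depend on the basis. If $N\lhd G$ and $U\res N$ is free, then $U_N$ is a lattice, and multiplication by $\sum_{x\in N}x$ induces an isomorphism $U_N\simeq U^N$. If moreover $U$ is a permutation module, then its point stabilizers meet $N$ trivially.

\begin{lemma}\label{summand}
Let $Z\lhd G$ and $Z\leqslant H\leqslant G$. Let $U$ be an $AG$-lattice such that $U\res Z$ is free and $U\res H$ is a permutation module. If $\F[G/H]$ is a direct summand of $\overline U_Z$, then $A[G/K]$ is a direct summand of $U$ for some complement $K$ of $Z$ in $H$.
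\end{lemma}

\begin{proof}
Let $\Omega$ be a basis of $U$ permuted by $H$. Then $Z$ acts freely on $\Omega$, and $\Omega/Z$ is a basis of $\overline U_Z$. Choose a split surjection $s:\overline U_Z\to\F[G/H]$ and an $H$-fixed vector $v\in\overline U_Z$ that $s$ sends to the trivial coset. Let $\lambda$ be the composite of $s$ with the augmentation. It is a $G$-invariant linear form, and $\lambda(v)=1$.

The vector $v$ is a combination of sums over $H$-orbits of $\Omega/Z$, and $\lambda$ kills the sum over any orbit of length greater than $1$. Hence there is $\omega\in\Omega$ such that $H$ fixes $Z\omega$ and $\lambda(\omega)\neq0$. The stabilizer $K$ of $\omega$ in $H$ is a complement of $Z$ in $H$.

We have $\lambda=\Tr_H^G(\mu)$, where $\mu$ is the $H$-invariant form giving the coefficient of the trivial coset in $s(-)$. As a form on $\overline U$, the map $\mu$ is a combination of sums over $H$-orbits of the dual basis $\{\eta^*:\eta\in\Omega\}$. So there is $\eta\in\Omega$, with stabilizer $S$ in $H$ say, such that
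$$\Tr_S^G(\eta^*)(\omega)=\sum_{gS\in G/S}(g\eta^*)(\omega)$$
is a unit of $A$. The terms of this sum are constant on the $K$-orbits of $G/S$, so $K$ fixes a coset $gS$. Since $S\cap Z=1$, we have $|S|\leq|H:Z|=|K|$, and therefore $K=gSg^{-1}$. Thus $\varphi=g\eta^*$ is a $K$-invariant form on $U$ for which $\Tr_K^G(\varphi)(\omega)$ is a unit.

Consider the homomorphisms $A[G/K]\to U\to A[G/K]$ given by $K\mapsto\omega$ and by $x\mapsto\sum_{yK}(y\varphi)(x)\,yK$. Their composite sends $K$ to an element with unit augmentation, so it is an automorphism.
\end{proof}

\begin{cor}\label{split}
Let $Z\lhd G$, and let $U$ be an $AG$-lattice such that $U\res Z$ is free and $\overline U_Z$ is a permutation module. Suppose that $U\res H$ is a permutation module whenever $Z\leqslant H<G$. Then $U=U_0\oplus U_1$, where $U_1$ is a permutation module and $G$ acts trivially on $(\overline{U_0})_Z$.
\end{cor}

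\begin{proof}
If $G$ acts nontrivially on $\overline U_Z$, then Lemma \ref{summand} gives a nonzero permutation summand of $U$. A complement to it satisfies the hypotheses again, and we conclude by induction on the rank.
\end{proof}

\begin{lemma}\label{local}
Let $U$ be an $AG$-lattice such that $\overline U$ is a permutation module. Suppose that $U\res{\langle g\rangle}$ is a permutation module for every $g$ lying in a point stabilizer of $\overline U$. Then $U$ is a permutation module.
\end{lemma}

\begin{proof}
Lift a permuted basis of $\overline U$ to a basis $\Omega$ of $U$. Let $\rho$ be the matrix representation afforded by $U$ and $\rho_0$ the representation by permutation matrices. Suppose that $\rho\equiv\rho_0\pmod{\pi^i}$, where $i\geq1$ and $\pi^iA\neq0$. Then
$$\rho(g)\equiv(1+\pi^ic(g))\rho_0(g)\pmod{\pi^{i+1}}$$
for a $1$-cocycle $c$ with values in $\End_\F(\overline U)\simeq\F[\Omega\times\Omega]$. By Shapiro's Lemma, $\mathrm H^1(G,\F[\Omega\times\Omega])$ is the direct sum of the groups $\Hom(G_\alpha\cap G_\beta,\F)$, where $(\alpha,\beta)$ runs over orbit representatives. The components of the class of $c$ are the maps $g\mapsto c(g)_{\alpha\beta}$.

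Let $g\in G_\alpha\cap G_\beta$. The image of $\beta$ in $U/\pi^iU$ is fixed by $g$. Since $U\res{\langle g\rangle}$ is a permutation module, this image lifts to a $g$-fixed vector $\beta+\pi^iw$ of $U$. Hence $c(g)\beta=\overline w-g\overline w$. The coefficient of $\alpha$ on the right is $0$, because $g$ fixes $\alpha$. So $c(g)_{\alpha\beta}=0$, and $c$ is a coboundary.

Consequently, after a change of basis congruent to $1$ modulo $\pi^i$, we have $\rho\equiv\rho_0\pmod{\pi^{i+1}}$. This process stops if $A\neq R$ and converges if $A=R$.
\end{proof}

\begin{lemma}\label{cyclic}
Let $C=\langle g\rangle$ have order $p^a$ and let $\fa\subseteq\fq$. An $(R/p^a\fa)C$-lattice $U$ that is a permutation module modulo $\fq$ is a permutation module modulo $\fa$.
\end{lemma}

\begin{proof}
We use induction on $a$, the case $a=0$ being clear. The induction hypothesis, applied to the ideal $p\fa$, shows that $V=U/p\fa U$ is a permutation module for $\langle g^p\rangle$. Write $V=V_0\oplus V_1$ as in Corollary \ref{split}, with $Z=1$. Then $C$ acts trivially on $\overline{V_0}$. It follows that $g$ acts trivially on $V_0/\fq V_0$ and that $g^p$ acts trivially on $V_0$.

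Lift the matrix of $g$ on $V_0$ to a matrix $1+X$ over $R$, with $X\equiv0\pmod\fq$. Since $\fq^{p-1}\subseteq p\pi R$, the binomial theorem gives $(1+X)^p-1=pX(1+Y)$ with $Y\equiv0\pmod\pi$. The left side vanishes modulo $p\fa$, so $X\equiv0\pmod\fa$. Thus $C$ acts trivially on $V_0/\fa V_0$.
\end{proof}

\begin{prop}\label{rigid}
Let $\fa\subseteq\fq$ and let $U$ be an $(R/p^e\fa)G$-lattice. Suppose that $U$ is a permutation module modulo $\fq$, with point stabilizers of exponent dividing $p^e$. Then $U$ is a permutation module modulo $\fa$.
\end{prop}

\begin{proof}
By Lemma \ref{cyclic}, the lattice $U/\fa U$ satisfies the hypotheses of Lemma \ref{local}.
\end{proof}

For the rest of this section $Z=\langle z\rangle$ is a group of order $p$. In its group ring we put $t=z-1$ and $[a]=1+z+\dots+z^{a-1}$ for $0\leq a<p$, so that $1+t[a]=z^a$. We also put
$$f(T)=\prod_{a=0}^{p-1}(T-[a]).$$
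Modulo the maximal ideal $[a]$ is congruent to $a$, so the differences between the roots of $f$ are units. We call a square matrix over $AZ$ \emph{standard} if it is conjugate to a diagonal matrix with entries in $Z$.

Suppose that $Z$ is central in $G$, that $U$ is an $AG$-lattice free over $Z$, and that $g\in G$ acts trivially on $\overline U_Z$. Then $g$ acts by a matrix over $AZ$, and
\begin{equation}\label{std}
\text{$U\res{\langle g,Z\rangle}$ is a permutation module if, and only if, this matrix is standard.}
\end{equation}
Indeed, $g$ must preserve each $Z$-orbit of a permuted basis, and orbit representatives form an $AZ$-basis on which $g$ acts diagonally. The converse is clear.

\begin{lemma}\label{noncyclic}
Let $Z$ be central in $G$, and let $M$ be a finitely generated $\F G$-module that is free over $Z$. Suppose that $G$ acts trivially on $M_Z$ and that $M\res{\langle g,Z\rangle}$ is a permutation module for all $g\in G$. Then $M$ is a permutation module.
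\end{lemma}

\begin{proof}
The group $G$ acts by matrices $\rho(g)$ over $\F Z=\F[t]/(t^p)$, and these are standard by \eqref{std}. Write $\rho(g)\equiv1+t\theta(g)\pmod{t^2}$. Then $\theta$ is a homomorphism from $G$ to the additive group of matrices over $\F$. Each $\theta(g)$ is diagonalizable with eigenvalues in $\F_p$, and $\rho(g)=1$ whenever $\theta(g)=0$. In particular, $\rho(G)$ is abelian.

The matrices $\theta(g)$ commute with one another. For $p$ odd this is seen from the coefficient of $t^2$ in $\rho(g)\rho(h)-\rho(h)\rho(g)$. For $p=2$ it holds because $\theta(g)$, $\theta(h)$ and their sum are all idempotent. So we may assume that $\theta(g)=\diag(\lambda_j(g))$ for homomorphisms $\lambda_j:G\to\F_p$. Put $\delta(g)=\diag(z^{\lambda_j(g)})$. Then $\rho\equiv\delta\pmod{t^2}$, and it suffices to show that $\rho$ is conjugate to $\delta$.

Suppose that $\rho\equiv\delta\pmod{t^i}$ with $2\leq i<p$, and write $\rho(g)\equiv\delta(g)+t^ic(g)\pmod{t^{i+1}}$. Then $c$ is again an additive homomorphism. Fix $g$ and write $\rho(g)=1+tB$. Since $\rho(g)$ is standard, $f(B)\equiv0\pmod{t^{p-1}}$. Moreover
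$$B\equiv\diag([\lambda_j(g)])+t^{i-1}c(g)\pmod{t^i}.$$
If $\lambda_j(g)=\lambda_l(g)=a$, then the $(j,l)$ entry of $f(B)$ is congruent to $t^{i-1}f'([a])c(g)_{jl}$ modulo $t^i$. As $f'([a])$ is a unit, $c(g)_{jl}=0$.

Thus the homomorphism $g\mapsto c(g)_{jl}$ vanishes on the kernel of $\lambda_j-\lambda_l$. It therefore equals $y_{jl}(\lambda_j-\lambda_l)$ for some $y_{jl}\in\F$. Put $Y=(y_{jl})$. Conjugation by $1+t^{i-1}Y$ adds $t^i(Y\theta(g)-\theta(g)Y)=-t^ic(g)$ to $\rho(g)$, modulo $t^{i+1}$. After this change of basis $\rho\equiv\delta\pmod{t^{i+1}}$, and the lemma follows by induction on $i$.
\end{proof}

\begin{lemma}\label{matrix}
Let $\Lambda=RZ$, and let $g$ be a square matrix over $\Lambda$ such that
$$g\equiv1\pmod{\fq\Lambda+t\Lambda}\qquad\text{and}\qquad g^p\equiv1\pmod{p\fq\Lambda}.$$
Then the image of $g$ over $(R/\fq)Z$ is standard.
\end{lemma}

\begin{proof}
Let $q$ generate $\fq$, and write $g=h+qX$ with $h=1+tB$. Put $\ad(B)(X)=BX-XB$. We have $q^2\in p\fq$, and $\sum_ix^iy^{p-1-i}\equiv(x-y)^{p-1}\pmod p$ in $\Z[x,y]$. Hence
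\begin{equation}\label{power}
g^p\equiv h^p+q\sum_{i=0}^{p-1}h^iXh^{p-1-i}\equiv h^p+q\,t^{p-1}\ad(B)^{p-1}(X)\pmod{p\fq\Lambda}.
\end{equation}

Let $\sigma=1+z+\dots+z^{p-1}$ and $\Lambda'=\Lambda/\sigma\Lambda\simeq R\otimes_{\Z_p}\Z_p[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. Over $\Lambda'$ we have $T^p-1=\prod_a(T-z^a)$, and $t^{p-1}=pw$ for a unit $w$. So $h^p-1$ and $t^pf(B)$ agree modulo $\sigma$. Both have entries in $t\Lambda$, and $t\Lambda\cap\sigma\Lambda=0$, so they are equal.

Multiplication by $t$ maps $\Lambda'$ isomorphically onto $t\Lambda$, which is an $R$-direct summand of $\Lambda$. Therefore \eqref{power} yields
$$pw\,f(B)+q\,t^{p-2}\ad(B)^{p-1}(X)\equiv0\pmod{p\fq\Lambda'}.$$
As $\Lambda'$ is $R$-free, we may cancel $p$. Over the Artinian local ring $\Gamma=\Lambda'/\fq\Lambda'$ we obtain
\begin{equation}\label{commutator}
f(B)=BW-WB,\qquad\text{where}\quad W=-w^{-1}(q/p)\,t^{p-2}\ad(B)^{p-2}(X).
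\end{equation}
The entries of $W$ lie in the maximal ideal $\fm$ of $\Gamma$. This is due to the factor $t^{p-2}$ when $p$ is odd, and to the factor $q/p$ when $p=2$.

In particular, $f(B)$ is nilpotent over $\Gamma$. By the Chinese Remainder Theorem we may change basis so that $B$ is block diagonal, with blocks $[a]+E_a$ and each $E_a$ nilpotent. The corresponding diagonal block of \eqref{commutator} reads
$$E_a\prod_{b\neq a}\bigl(E_a+[a]-[b]\bigr)=E_aW_{aa}-W_{aa}E_a,$$
and the product over $b$ is invertible. So the ideal $I$ generated by the entries of $E_a$ satisfies $I\subseteq\fm I$. By Nakayama's Lemma, $E_a=0$.

Thus $B$ is conjugate over $\Gamma$ to a diagonal matrix with entries of the form $[a]$. Lift the conjugating matrix to the local ring $(R/\fq)Z$. Since $t\sigma=0$, this lift conjugates $1+tB$ to a diagonal matrix with entries in $Z$. Finally, $g\equiv1+tB\pmod{\fq\Lambda}$.
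\end{proof}

\section{Proof of main Theorem}

We begin with a central subgroup of order $p$.

\begin{prop}\label{step}
Let $Z$ be a central subgroup of $G$ of order $p$, and let $U$ be an $(R/p^e\fq)G$-lattice that is free over $Z$. Suppose that $U_Z$ is a permutation module modulo $\fq$, and that its point stabilizers in $G/Z$ have exponent dividing $p^e$. Then $U$ is a permutation module modulo $\fq$.
\end{prop}

\begin{proof}
We use induction on $|G|$, the case $G=Z$ being clear. The hypotheses pass to subgroups containing $Z$, so $U\res H$ is a permutation module modulo $\fq$ whenever $Z\leqslant H<G$. Write $U/\fq U=U_0\oplus U_1$ as in Corollary \ref{split}. If $U_0=0$ we are done. Otherwise $\overline U_Z$ has a trivial direct summand. Then $G/Z$ is itself a point stabilizer, so its exponent divides $p^e$. We distinguish two cases.
\begin{enumerate}
\item Suppose that $G/Z$ is not cyclic. For every $g\in G$ the subgroup $\langle g,Z\rangle$ is proper, so $U_0\res{\langle g,Z\rangle}$ is a permutation module. By Lemma \ref{noncyclic}, $\overline{U_0}$ is a permutation module. By Lemma \ref{local}, so is $U_0$.

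\item Suppose that $G=\langle g,Z\rangle$, and put $H=\langle g^p,Z\rangle$. Then $1<|G/Z|\leq p^e$. The point stabilizers of $(U/\fq U)\res H$ meet $Z$ trivially, so they have order at most $p^{e-1}$. We apply Proposition \ref{rigid} to $U\res H$, with $e-1$ in place of $e$ and with $\fa=p\fq$. It shows that $V=U/p\fq U$ is a permutation module for $H$.

Every proper subgroup of $G$ containing $Z$ lies in $H$. So Corollary \ref{split} gives $V=V_0\oplus V_1$, where $V_1$ is a permutation module and $G$ acts trivially on $(\overline{V_0})_Z$. On $\overline{V_0}$ the element $g$ acts by a matrix $1+tB$, and hence $g^p$ acts by $1+t^pB^p=1$. As $V_0\res H$ is a permutation module, $g^p$ acts trivially on $V_0$. Likewise $(V_0/\fq V_0)_Z$ is a permutation module, being a summand of $(U/\fq U)_Z$, so $g$ acts trivially on it.

Any lift to $RZ$ of the matrix of $g$ on $V_0$ therefore satisfies the hypotheses of Lemma \ref{matrix}. By that lemma and \eqref{std}, $V_0/\fq V_0$ is a permutation module for $G$. Hence so is $U/\fq U=V_0/\fq V_0\oplus V_1/\fq V_1$.\qedhere
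\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $|N|$. If $N=1$, the theorem follows from Proposition \ref{rigid}. Otherwise let $Z\leqslant N$ be a subgroup of order $p$ that is central in $G$.

The $(R/p^e\fa)[G/Z]$-lattice $U_Z$ is free over $N/Z$, and $(U_Z)^{N/Z}\simeq U_N\simeq U^N$. By induction, $U_Z$ is a permutation module modulo $\fa$, and hence modulo $\fq$. Its point stabilizers meet $N/Z$ trivially, so they embed in $G/N$ and have exponent dividing $p^e$. Proposition \ref{step}, applied to $U/p^e\fq U$, shows that $U$ is a permutation module modulo $\fq$.

The point stabilizers of $U/\fq U$ meet $N$ trivially, so they too have exponent dividing $p^e$. By Proposition \ref{rigid}, $U$ is a permutation module modulo $\fa$.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem \ref{units}]
As in \cite{Weiss}, let $G=H\times P$ act on $U=AP$ by $(h,x)\cdot v=\alpha(h)vx^{-1}$, and take $N=1\times P$. Then $U\res N$ is free of rank $1$. Since each $\alpha(h)$ has augmentation $1$, the module $U^N$ is trivial. By Theorem \ref{main}, $(R/\fa)P$ has a basis permuted by $G$. This basis is a single orbit $uP$ under $N$. The element $u$ generates $(R/\fa)P$ as a right module, so it is a unit. For $h\in H$ we have $\alpha(h)u=u\psi(h)$ for a unique $\psi(h)\in P$, and $\psi$ is a homomorphism.

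Now let $\phi:AH\to AP$ be an isomorphism, and let $\chi(h)\in A^\times$ be the augmentation of $\phi(h)$. Composing $\phi$ with the automorphism $h\mapsto\chi(h)^{-1}h$ of $AH$, we may assume that $\phi(H)\leqslant V(AP)$. By the first part, $\psi$ then extends to an isomorphism $\F H\to\F P$. So $\psi$ is bijective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iso}]
Take $R=\Z_p$ and $\fa=\fq$, so that $A=\Z/p^n\Z$. Let $\phi:A[[H]]\to A[[P]]$ be an isomorphism. As above, we may assume that it preserves the augmentation.

For each open normal subgroup $Q$ of $P$, the image of $H$ in $V(A[P/Q])$ is a finite $p$-group of exponent dividing $p^e$. Let $\Sigma_Q$ be the set of units of $\F_p[P/Q]$ that conjugate the image of $H$ in $\F_p[P/Q]$ into $P/Q$. This set is finite, and it is nonempty by Theorem \ref{units}. The inverse limit of the sets $\Sigma_Q$ is therefore nonempty.

Reducing $\phi$ modulo $p$ and conjugating by an element of this limit, we obtain a topological isomorphism $\F_p[[H]]\to\F_p[[P]]$ that maps $H$ into $P$. The image of $H$ is a closed subgroup whose span is dense in $\F_p[[P]]$, so it equals $P$.
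\end{proof}

For Theorem \ref{blocks} we quote a result of Puig (\cite[Section 7]{Puig}, see \cite[Theorem 9.11.2]{Lin}). If a bimodule with endopermutation source induces a Morita equivalence between two block algebras over an algebraically closed field of characteristic $p$, then the blocks have isomorphic defect groups and fusion systems. We also use that a bimodule for two blocks is relatively projective with respect to the product of their defect groups.

\begin{proof}[Proof of Theorem \ref{blocks}]
In both parts let $M$ be a bimodule inducing the given equivalence. Then $\overline M$ induces a Morita equivalence over $\F$, and so is indecomposable.
\begin{enumerate}
\item Following Puig's argument over $R$, let $D\times P$ act by conjugation on $U=\End_A(M)$. Since $M$ is free over $AP$, so is $U$. Moreover $U^P=\End_{AP}(M)\simeq A\otimes_RB$, with $D$ acting by conjugation. This is a summand of $AL$, and hence a permutation module. By Theorem \ref{main}, $\End_\F(\overline M)$ is a permutation module for $D\times P$. Now $\overline M$ has a vertex contained in $D\times P$, and a source is a summand of the restriction of $\overline M$ to that vertex. So the source is an endopermutation module. By Puig's result, the fusion system of $B$ is isomorphic to that of $P$ on itself. That is, $B$ is nilpotent and $D\simeq P$.

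\item Here $\fq=\pi R$. Regard $M$ as a lattice for $D\times D'$, which is free over $D'$. Since $D'$ is a normal defect group, its augmentation ideal generates the radical $J$ of $\overline{B'}$. So $\overline M_{D'}\simeq\overline M\otimes_{\overline{B'}}\overline{B'}/J$ is a semisimple $\overline B$-module, and the normal $p$-subgroup $D$ acts trivially on it. By Theorem \ref{main}, $\overline M$ is a permutation module for $D\times D'$. Thus it has trivial source, and $D\simeq D'$ by Puig's result.

Trivial source modules lift to $R$, so $\overline M$ is the reduction of a $(B,B')$-bimodule $\widehat M$ that is $R$-free and has trivial source. As a right $B'$-module, $\widehat M$ is a projective generator, because its reduction is one. The natural map $B\to\End_{B'}(\widehat M)$ is bijective modulo $p$, and hence bijective. So $\widehat M$ induces a Morita equivalence.\qedhere
\end{enumerate}
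\end{proof}

\section{Counterexamples}

We keep the notation $Z=\langle z\rangle$ and $t=z-1$. The first example shows that the modulus in Theorem \ref{main} is exact, for every nontrivial quotient $G/N$ and every nonzero $\fa$.

\begin{example}\label{ex1}
Let $H$ be any $p$-group of exponent $p^e>1$, and let $g\in H$ have order $p^e$. Put $G=H\times Z$ and $N=Z$. Write $\fa=\pi bR\subseteq\fq$ with $b\neq0$, and put $A=R/p^ebR$. The ideal $p^ebR$ is the smallest one properly containing $p^e\fa$.

Since $t^p\in ptRZ$, raising to the power $p$ maps $1+ctRZ$ into $1+pctRZ$ for each $c\in R$. So $v=1+bt^{p-1}$ satisfies $v^{p^e}=1$ in $AZ$. Let $V$ be $AZ$ with $g$ acting as multiplication by $v$, and let $U$ be the module induced from $\langle g\rangle\times Z$ to $G$. Then $U\res N$ is free, and $U^N\simeq A[H/\langle g\rangle]$ is a permutation module.

On the other hand, $v$ is not congruent modulo $\fa$ to an element of $Z$. Indeed, $v\not\equiv1\pmod\fa$, while $v\equiv1$ modulo $(\pi,t^2)$; for $p=2$ this uses $b\in2R$. By \eqref{std}, $V$ is not a permutation module modulo $\fa$. Since $V$ is a summand of the restriction of $U$ to $\langle g\rangle\times Z$, neither is $U$.

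In particular, for $p$ odd, $R=\Z_p$ and $b=1$, we obtain a $(\Z/p^e\Z)G$-lattice that satisfies both hypotheses of Theorem \ref{main} and is not a permutation module even modulo $p$. The homomorphism $g\mapsto v$ shows in the same way that the modulus in the first assertion of Theorem \ref{units} cannot be improved.
\end{example}

The second example shows that $\fq$ cannot in general be replaced by $\pi R$ in the second hypothesis of Theorem \ref{main}, even in characteristic zero.

\begin{example}\label{ex2}
Suppose that $R$ contains a primitive $p$-th root of unity $\zeta$, which is always so for $p=2$. Let $G=\langle g\rangle\times Z$ be elementary abelian of order $p^2$, and let $g$ act on $U=(RZ)^2$ by
$$\begin{pmatrix}\zeta&t\\0&1\end{pmatrix}.$$
This matrix has order $p$. The lattice $U$ is free over $Z$, and $G$ acts trivially on $\overline U_Z$. On $\overline U$ the element $g$ acts as $1+t\theta$, with $\theta$ nilpotent and nonzero. This matrix is not standard, so $\overline U$ is not a permutation module. For $R=\Z_2$ we see that the condition modulo $4$ cannot be weakened to a condition modulo $2$.
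\end{example}

\begin{thebibliography}{99}

\bibitem{BKL} R.~Boltje, R.~Kessar and M.~Linckelmann, \emph{On Picard groups of blocks of finite groups}, J. Algebra 558 (2020).

\bibitem{Est} M.~Estanislau, \emph{A recognition theorem for permutation modules over $p$-groups extending Weiss' Theorem}, arXiv preprint, November 2025.

\bibitem{GMR} D.~Garc\'ia-Lucas, L.~Margolis and \'A.~del R\'io, \emph{Non-isomorphic $2$-groups with isomorphic modular group algebras}, J. Reine Angew. Math. 783 (2022).

\bibitem{Higman} D.~G.~Higman, \emph{On isomorphisms of orders}, Michigan Math. J. 6 (1959).

\bibitem{Lin} M.~Linckelmann, \emph{The Block Theory of Finite Group Algebras, Volume II}, Cambridge University Press, 2018.

\bibitem{LM} M.~Livesey and C.~Marchi, \emph{Picard groups for blocks with normal defect groups and linear source bimodules}, J. Pure Appl. Algebra 226 (2022).

\bibitem{MSZ} J.~W.~MacQuarrie, P.~Symonds and P.~A.~Zalesskii, \emph{Infinitely generated pseudocompact modules for finite groups and Weiss' Theorem}, Adv. Math. 361 (2020), 106925.

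\bibitem{MZ} J.~W.~MacQuarrie and P.~A.~Zalesskii, \emph{A characterization of permutation modules extending a theorem of Weiss}, Doc. Math. 25 (2020).

\bibitem{Maranda} J.-M.~Maranda, \emph{On $\mathfrak P$-adic integral representations of finite groups}, Canad. J. Math. 5 (1953).

\bibitem{MS} L.~Margolis and T.~Sakurai, \emph{Where isomorphisms of group algebras fail to lift}, preprint, 2025.

\bibitem{Puig} L.~Puig, \emph{On the Local Structure of Morita and Rickard Equivalences between Brauer Blocks}, Progr. Math. 178, Birkh\"auser, 1999.

\bibitem{RS} K.~W.~Roggenkamp and L.~L.~Scott, \emph{Isomorphisms of $p$-adic group rings}, Ann. of Math. 126 (1987).

\bibitem{Tuz} D.~Tuzzolo, \emph{Short Jennings series and the modular isomorphism problem}, arXiv:2610.40868.

\bibitem{Weiss} A.~Weiss, \emph{Rigidity of $p$-adic $p$-torsion}, Ann. of Math. 127 (1988).

\bibitem{ZZ} K.~Zhang and Y.~Zhou, \emph{Blocks with one simple module and solvable groups}, arXiv:2611.29140.

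\end{thebibliography}
\end{document}
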